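\documentclass[a4paper]{amsart}
\usepackage{fullpage,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\V{\mathbb V}\def\W{\mathbb W}
\def\bS{\mathbb S}\def\G{\mathbb G}
\def\cL{\mathcal L}\def\cI{\mathcal I}\def\cE{\mathcal E}
\def\cO{\mathcal O}\def\cW{\mathcal W}\def\cF{\mathcal F}
\def\Gr{\mathrm{Gr}}\def\tr{\mathrm{tr}}\def\BB{\mathrm{BB}}

\title{Baily--Borel compactifications of high level are Kobayashi hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the Baily--Borel compactification attached to an integral polarized variation of Hodge structures is Kobayashi hyperbolic, boundary included, once the monodromy is trivial modulo an integer that is large in terms of the rank alone. Every normal variety with a quasi-finite period map therefore has a finite \'etale cover which is a Zariski open subset of a compact hyperbolic variety. At arbitrary level, we deduce that such a variety is hyperbolically embedded in its Baily--Borel compactification.

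The proof has two ingredients. One is a Poincar\'e inequality for variations of high level on plane domains, which is insensitive to their singularities. The other is the construction, on every subvariety of the compactification, of a variation of the same level with generically immersive period map.

The Poincar\'e inequality also yields an Arakelov--Nevanlinna inequality with no counting function.
\end{abstract}
\maketitle

\section{Introduction}

Let $Y$ be a complex algebraic variety that carries an integral polarized variation of Hodge structures with quasi-finite period map. Then $Y$ is hyperbolic, but its compactifications need not be: the modular curve of level $5$ is a punctured sphere.

For locally symmetric varieties, Nadel \cite{Nad} discovered that a sufficiently high level forces every entire curve of a compactification into the boundary. Brotbek and Brunebarbe \cite[Theorem 1.7]{BB} derived the same conclusion for arbitrary variations from their Arakelov--Nevanlinna inequality. Related results are due to Deng \cite{Den} and Brunebarbe \cite{Bru}. In these theorems the required level depends on $Y$, and nothing is asserted about curves inside the boundary. For a general compactification nothing can be asserted, since the boundary may contain rational curves.

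We show that the Baily--Borel compactification, recently constructed in general by Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT}, has no entire curve at all when the level is high, and that the threshold depends only on the rank.

\subsection{The main result}
An \emph{integral variation} $\V=(\cL,\cF^\bullet,Q)$ is a polarized variation of pure Hodge structures on a local system $\cL$ of free $\Z$-modules. We say that $\cL$, or $\V$, has \emph{level $m$} if $\cL/m\cL$ is constant.

Let $X$ be a smooth connected projective variety, $D\subset X$ a simple normal crossing divisor, and $\V$ an integral variation of level $m\geq3$ on $X\setminus D$. Its local monodromies are unipotent (Lemma \ref{lem:Mink}). Denote by $\bar L_\V=\bigotimes_p\det\bar\cF^p$ the canonical extension of the Griffiths line bundle. We use the following result of \cite{BFMT}:
\begin{quote}
\emph{For an integral variation with unipotent local monodromies, $\bar L_\V$ is semiample.}
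\end{quote}
Hence there is a surjective morphism with connected fibres
\[\phi:X\longrightarrow P:=\mathrm{Proj}\bigoplus_{j\geq0}H^0(X,\bar L_\V^{\,j})\]
onto a normal projective variety, and a positive power of $\bar L_\V$ is the pull-back of an ample line bundle. Suppose that $X\setminus D$ is a resolution of a normal variety $Y$ and that $\V$ comes from a variation on $Y$ with quasi-finite period map. Then $Y$ is a Zariski open subset of $P$, and $P$ is its Baily--Borel compactification $Y^{\BB}$ \cite{BFMT}.

\begin{theorem}\label{thm:main}
For every $k\geq1$ there is an integer $m_0(k)\geq 3$ with the following property. If $\V$ has rank $k$ and level $m\geq m_0(k)$, then the projective variety $P$ is Kobayashi hyperbolic.
\end{theorem}

For a variety $Y$ with an integral variation, let $Y(m)$ be the connected finite \'etale cover defined by the kernel of the monodromy modulo $m$.

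\begin{corollary}\label{cor:envelope}
Let $Y$ be an irreducible normal variety carrying an integral variation of rank $k$ with quasi-finite period map. For every $m\geq m_0(k)$, the cover $Y(m)$ is a Zariski open subset of the Kobayashi hyperbolic projective variety $Y(m)^{\BB}$.
\end{corollary}

The theory of compact hyperbolic spaces \cite{Kob} thus applies to $Y(m)^\BB$. For instance, every holomorphic map from a punctured disc to $Y(m)^\BB$ extends across the puncture, even if its image lies in the boundary. The holomorphic maps from a fixed compact Riemann surface to $Y(m)^\BB$ form a compact space, with no condition on where they meet the boundary.

\begin{remark}
The question that motivated \cite{BB} is Griffiths' conjectural Second Main Theorem for arbitrary pairs \cite[Remark 1.4]{BB}. Guo, Hou and Xie \cite{GHX1,GHX2} have proved it for surfaces. It remains open in higher dimensions, and we do not settle it here. Our results concern the other theme of \cite{BB}, Nadel's theorem.
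\end{remark}

\subsection{Examples}

\begin{example}
For the moduli space of principally polarized abelian varieties with level structure, Hwang and To \cite{HT} bounded the level in Nadel's theorem in terms of the dimension. The boundary strata of the Satake compactification are moduli spaces of the same kind, so this case of Theorem \ref{thm:main} can be reached by induction. For a general period map there is no such description of the boundary.
\end{example}

\begin{example}
Let $Y$ be the normalization of a component of a moduli space of polarized manifolds with trivial canonical bundle, with a level $m$ structure on the torsion-free part of the primitive middle cohomology. The period map is quasi-finite by the local Torelli theorem. So $Y^\BB$ is Kobayashi hyperbolic as soon as $m$ is large in terms of the middle Betti number.
\end{example}

\subsection{Two applications}

\subsubsection{Hyperbolic embedding}
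The first application needs no level structure. For locally symmetric varieties it goes back to Kobayashi--Ochiai \cite{KO} and Borel \cite{Bor}. For general period maps, the extension of holomorphic maps from punctured polydiscs is known \cite{Den,BFMT}. To our knowledge the stronger statement below is new.

\begin{theorem}\label{thm:emb}
Every normal variety $Y$ carrying an integral variation with quasi-finite period map is hyperbolically embedded in $Y^{\BB}$.
\end{theorem}

\subsubsection{An Arakelov--Nevanlinna inequality without counting function}
Let $B$ be a non-compact Riemann surface with a parabolic exhaustion function $\sigma$, and put $B(t)=\{\sigma<t\}$. As in \cite{BB}, write
\[\mathfrak X_\sigma(r)=\int_1^r\chi(B(t))\frac{dt}t,\qquad T_\omega(r)=\int_1^r\Big(\int_{B(t)}\omega\Big)\frac{dt}t .\]
The inequality of \cite[Theorem 4.1]{BB} involves the counting function of the singular set of the variation. At high level this term can be dropped. The integer $m_1(k)$ below is that of Theorem \ref{thm:Poinc}.

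\begin{theorem}\label{thm:AN}
There is an absolute constant $C$ with the following property. Let $\Sigma\subset B$ be closed and discrete, and let $\V$ be an integral variation of rank $k$ and level $m\geq m_1(k)$ on $B\setminus\Sigma$. Let $\omega$ be the Chern form of its Griffiths line bundle. Then
\[T_\omega(r)\leq -Ck^9\,\mathfrak X_\sigma(r)+O(\log r)\]
for all $r$ outside a set of finite Lebesgue measure.
\end{theorem}

\subsection{A Poincar\'e inequality on plane domains}
We say that a complex local system with monodromy $\rho$ has \emph{trace level $m$} if
\[\tr\big((\rho(\gamma_1)-1)\cdots(\rho(\gamma_j)-1)\big)\in m^j\Z\]
for all $j\geq1$ and all loops $\gamma_1,\dots,\gamma_j$. This holds for the complexification of an integral local system of level $m$. It is preserved by pull-back and by semisimplification.

\begin{theorem}\label{thm:Poinc}
There are integers $m_1(k)\geq3$, increasing with $k$, with the following property. Let $\Omega\subset\C$ be a domain and $\Sigma\subset\Omega$ a closed discrete subset. Consider on $\Omega\setminus\Sigma$ a polarized complex variation of Hodge structures of rank $k$ and trace level $m\geq m_1(k)$, with Higgs field $\vartheta\,dz$. Then
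\begin{equation}\label{eq:Poinc}
\int_\Omega\varphi^2|\vartheta|^2\,dx\,dy\leq768\,k^9\int_\Omega|\nabla\varphi|^2\,dx\,dy
\end{equation}
for every real Lipschitz function $\varphi$ with compact support in $\Omega$. If $\Omega=\C$, then $\vartheta=0$.
\end{theorem}

Here $|\vartheta|$ is the Hilbert--Schmidt norm for the Hodge metric. The bound on the monodromy of short loops is the one behind Deligne's finiteness theorem \cite{Del87}. We globalize using the decompositions of planar metric spaces that originate with Klein, Plotkin and Rao \cite{KPR}. Biswal, Lee and Rao \cite{BLR} used such decompositions to bound eigenvalues of graphs.

\subsection{Variations on the boundary}
The second ingredient supplies a variation to which Theorem \ref{thm:Poinc} applies, wherever the entire curve lies.

\begin{theorem}\label{thm:boundary}
Let $\V$ have rank $k$ and level $m\geq3$, and let $Z\subset P$ be an irreducible closed subvariety of positive dimension. Then some smooth dense Zariski open subset $Z^\circ\subset Z$ carries a polarized complex variation of Hodge structures of rank at most $2^{k^2}$ and trace level $m$ whose period map is immersive.
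\end{theorem}

Limit Hodge structures live on the strata of $X$, which may dominate $Z$ only through covers of uncontrolled degree. An entire curve in $Z$ does not lift to such a cover. The point is therefore to descend to $Z$ itself without losing the level. We do this by showing that a certain limit line is invariant under the monodromy around a whole fibre of $\phi$.

The idea that limits of the Hodge filtration are constant along the fibres is due to Green, Griffiths and Robles \cite{GGR}, and closely related arguments appear in \cite{BFMT}. We give complete proofs of what we need.

\subsection{Organization of the paper}
Theorem \ref{thm:Poinc} is proved in Section \ref{sec:Poinc}. Section \ref{sec:Hodge} recalls the facts on degenerations that we use and studies the limit line. Section \ref{sec:main} contains the proofs of Theorems \ref{thm:boundary} and \ref{thm:main}, and Section \ref{sec:appl} those of the applications.

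\section{A Poincar\'e inequality for variations of high level}\label{sec:Poinc}

\subsection{Flat sections}
Consider a polarized complex variation of rank $k$ on a plane domain. Its flat connection is $\nabla^h+\vartheta\,dz+\vartheta^*d\bar z$, where $\nabla^h$ is unitary for the Hodge metric and $\nabla^h_{\bar z}\vartheta=0$. The endomorphism $\vartheta$ is nilpotent at every point.

A local flat section $v$ satisfies $\nabla^h_zv=-\vartheta v$ and $\nabla^h_{\bar z}v=-\vartheta^*v$. Consequently
\begin{equation}\label{eq:flat}
\partial_z\|v\|^2=-2\langle\vartheta v,v\rangle,\qquad
\partial_z\partial_{\bar z}\|v\|^2=2\|\vartheta v\|^2+2\|\vartheta^*v\|^2 .
\end{equation}
At a point where $\|v\|=1$, this gives
\begin{equation}\label{eq:logflat}
\partial_z\partial_{\bar z}\log\|v\|^2=2\|(\vartheta v)^\perp\|^2+2\|(\vartheta^*v)^\perp\|^2,
\end{equation}
where $\perp$ denotes the component orthogonal to $v$. The same formulas hold in exterior powers.

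\subsection{Unipotent monodromy}

\begin{lemma}\label{lem:unip}
Let $\Omega'$ be an open set on each component of which the monodromy group is unipotent. For every real Lipschitz function $\psi$ with compact support in $\Omega'$,
\[\int\psi^2|\vartheta|^2\leq64\,k^9\int|\nabla\psi|^2 .\]
\end{lemma}

\begin{proof}
We may assume that $\Omega'$ is connected. Choose a complete flat flag $\cL_1\subset\dots\subset\cL_k$ with constant graded pieces. Let $v_j$ be a flat generator of $\det\cL_j$, and put $b=\sum_j\log\|v_j\|^2$.

At a given point, write $\vartheta=(\vartheta_{ij})$ in an orthonormal basis adapted to the flag. Decompose $\vartheta=d+o$ into its diagonal and off-diagonal parts. By \eqref{eq:flat} and \eqref{eq:logflat},
\[\partial_zb=-2\sum_j\sum_{i\leq j}\vartheta_{ii},\qquad
\partial_z\partial_{\bar z}b=2\sum_{i\neq j}|i-j|\,|\vartheta_{ij}|^2 .\]
In particular $|\nabla b|\leq4k^{3/2}|\vartheta|$ and $\Delta b\geq8|o|^2$.

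Nilpotency lets us control $d$ by $o$. For $0\leq t\leq1$, the eigenvalues of $d+to$ lie in the union of the closed discs of radius $|o|$ centred at the $\vartheta_{ii}$. By continuity in $t$, each connected component of this union contains an eigenvalue of $\vartheta$, and so contains $0$. Hence $|\vartheta_{ii}|\leq2k|o|$ for all $i$. It follows that $|\vartheta|^2\leq5k^3|o|^2$, and therefore $\Delta b\geq k^{-3}|\vartheta|^2$.

Integration by parts now gives
\[k^{-3}\int\psi^2|\vartheta|^2\leq-2\int\psi\,\nabla\psi\cdot\nabla b\leq8k^{3/2}\int|\psi|\,|\vartheta|\,|\nabla\psi| .\]
We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Short loops}
Let $K$ be a compact connected smoothly bounded subset of the domain of the variation, and let $\varepsilon>0$. Equip $K$ with the length metric of $(|\vartheta|^2+\varepsilon)|dz|^2$. It is then a geodesic metric space.

\begin{lemma}\label{lem:short}
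Suppose that the variation has trace level $m>k(e^{4R+2}+1)$. Then its monodromy group on any open ball of radius $R$ in $K$ is unipotent.
\end{lemma}

\begin{proof}
Let $x$ be the centre of the ball. Cut a loop into short arcs and join their endpoints to $x$ by geodesics. This shows that the monodromy group is generated by loops $\gamma$ at $x$ of length at most $2R+1$.

By \eqref{eq:flat}, a flat section satisfies $|d\log\|v\||\leq2|\vartheta||dz|$. So $\rho(\gamma)$ has operator norm at most $e^{4R+2}$ for the Hodge metric at $x$. The endomorphisms $a_\gamma=(\rho(\gamma)-1)/m$ then have norm less than $1/k$. The trace of a non-empty product of them is an integer of absolute value less than $1$, hence zero.

Thus the trace vanishes on the non-unital algebra generated by the $a_\gamma$, and all elements of this algebra are nilpotent. By Engel's theorem they are strictly upper triangular in a common basis.
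\end{proof}

\subsection{Planar metric spaces}
We use the theorem of J\o rgensen and Lang \cite{JL}, which sharpens one of Fujiwara and Papasoglu \cite{FP}: \emph{a geodesic metric space with a continuous injective map to the plane has Nagata dimension at most $2$.} For the spaces $K$ above, this means that there is a constant $c$ with the following property.
\begin{quote}
$(*)$ For every $\delta>0$, the space $K$ has a cover by sets of diameter at most $c\delta$ such that each subset of diameter at most $\delta$ meets at most three of them.
\end{quote}
The constant $c$ can be taken independent of $K$ and of its metric. Indeed, any sequence of such spaces can be placed in a row in the plane and joined by arcs. This produces one planar geodesic space that contains them all isometrically.

\begin{proof}[Proof of Theorem \ref{thm:Poinc}]
Define
\[\delta^2=12288\,k^9,\qquad R=(c+1)\delta,\]
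and let $m_1(k)$ be the least integer greater than $k(e^{4R+2}+1)$.

Assume first that $\varphi$ has compact support in $\Omega\setminus\Sigma$. Choose $K\subset\Omega\setminus\Sigma$ whose interior contains this support, and fix $\varepsilon>0$. Take a cover $(A_j)$ of $K$ as in $(*)$, and put
\[\eta_j=\max\big(0,\,1-4\,\mathrm{dist}(\cdot,A_j)/\delta\big).\]
On a ball of radius $\delta/4$, at most three of the $\eta_j$ are not identically zero. Hence
\[1\leq\sum_j\eta_j^2\leq3,\qquad\sum_j|\nabla\eta_j|^2\leq48\,\delta^{-2}(|\vartheta|^2+\varepsilon)\quad\text{almost everywhere}.\]
The support of $\eta_j$ lies in an open ball of radius $R$. By Lemma \ref{lem:short}, we may apply Lemma \ref{lem:unip} to each $\varphi\eta_j$. Summing over $j$, we obtain
\[\int\varphi^2|\vartheta|^2\leq64\,k^9\sum_j\int|\nabla(\varphi\eta_j)|^2
\leq384\,k^9\int|\nabla\varphi|^2+\frac12\int\varphi^2(|\vartheta|^2+\varepsilon).\]
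Letting $\varepsilon\to0$ proves \eqref{eq:Poinc} in this case.

In general, the support of $\varphi$ contains finitely many points of $\Sigma$. Logarithmic cut-offs give Lipschitz functions $0\leq\chi_j\leq1$ that vanish near these points, tend to $1$ elsewhere, and satisfy $\int|\nabla\chi_j|^2\to0$. Apply the first case to $\varphi\chi_j$ and use Fatou's lemma.

Finally, if $\Omega=\C$, there are compactly supported $\varphi_j$ tending pointwise to $1$ with $\int|\nabla\varphi_j|^2\to0$. Then \eqref{eq:Poinc} forces $\vartheta=0$.
\end{proof}

\section{The limit line}\label{sec:Hodge}

In this section $X$, $D$, $\V$ and $\phi:X\to P$ are as in the introduction, and the level is $m\geq3$.

\subsection{Reduction to a Hodge line}

\begin{lemma}\label{lem:Mink}
Let $g$ be an integral matrix congruent to $1$ modulo $m\geq3$. The only root of unity that can be an eigenvalue of $g$ is $1$.
\end{lemma}

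\begin{proof}
If $\zeta$ is such an eigenvalue, then $(\zeta-1)/m$ is an algebraic integer whose conjugates all have absolute value less than $1$.
\end{proof}

Together with the monodromy theorem, this shows that the local monodromies of $\V$ are unipotent.

Let $\W=\bigotimes_f\Lambda^f\V$, where $f$ runs over the distinct ranks of the $\cF^p$ other than $0$ and $k$. This is an integral variation of level $m$ and rank at most $2^{k^2}$. Its deepest Hodge bundle is a line bundle. The canonical extension $\bar L$ of that line bundle is isomorphic to $\bar L_\V$. Indeed, a repeated step $\cF^p=\cF^{p-1}$ is flat by transversality. Its determinant has finite monodromy by \cite[4.2.8]{Del71}, hence trivial monodromy by Lemma \ref{lem:Mink}.

After a Tate twist, $\W$ has weight $n$, Hodge indices between $0$ and $n$, and $h^{n,0}=1$. Write $\bar\cW$ for its canonical extension, $F^\bullet$ for the extended Hodge filtration, and $Q$ for the polarization. Thus $\bar L=F^n$.

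Let $\cI$ be the direct image on $X$ of the local system of lattices of $\W$. The local sections of $\cI_\C$ are the single-valued flat sections outside $D$, and they extend holomorphically to sections of $\bar\cW$. Since $\W$ has level $m$, the quotient $\cI/m\cI$ is a subsheaf of a constant sheaf on $X$.

\subsection{Recollection on degenerations}
A \emph{stratum} $S$ is a connected component of the set of points lying on exactly the components $D_i$, $i\in I$, of $D$. We allow $I=\emptyset$.

Let $N_i$ be the logarithm of the local monodromy around $D_i$. It acts on $\bar\cW|_{D_i}$ as a multiple of the residue. For $y\in S$ we have $\cI_{\C,y}=\bigcap_{i\in I}\ker N_i\subset\bar\cW_y$. Put $N_I=\sum_{i\in I}N_i$, and let $W^I$ be its monodromy filtration centred at $n$. This is a filtration by subbundles along the closure $\bar S$.

We use the following standard facts \cite{Sch,CK,CKS}.
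\begin{enumerate}
\item[(H1)] For $y\in S$, the pair $(W^I,F_y)$ is a mixed Hodge structure polarized by $N_I$, for the rational structure given by a choice of local coordinates. Each $N_i$, $i\in I$, has type $(-1,-1)$ for its Deligne bigrading $\bar\cW_y=\bigoplus_{0\leq a,b\leq n}H^{a,b}$.
\item[(H2)] The graded pieces $\G_a=\Gr_a^{W^I}$ are polarizable rational variations of Hodge structures on $S$. Their canonical extensions to $\bar S$ are the graded pieces of $\bar\cW|_{\bar S}$.
\item[(H3)] Let $y\in\bar S$ lie on exactly the components indexed by $J\supset I$, and let $c_j>0$. Then $W^J$ induces on $\Gr^{W^I}_a\bar\cW_y$ the monodromy filtration of $\sum_{j\in J\setminus I}c_jN_j$ centred at $a$.
\end{enumerate}

\subsection{Definition of the limit line}
Let $y\in S$, and let $s$ generate $F^n_y$. There is a unique $\ell$ with $F^n_y=H^{n,\ell}$, and by (H2) it depends only on $S$. Duality and Hodge symmetry show that $\bigoplus_aH^{a,0}=H^{n-\ell,0}$, and that this space is a line. We define
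\[\lambda(y):=H^{n-\ell,0}=\C\,N_I^\ell s .\]
Every $N_i$ with $i\in I$ kills this line, so $\lambda(y)\subset\cI_{\C,y}$. The bigrading also gives
\begin{equation}\label{eq:FW}
F^{n-\ell}\cap W^I_{n-\ell}=\lambda(y),\qquad F^{n-\ell-1}\cap W^I_{n-\ell-1}=0 .
\end{equation}
Along $S$, the lines $\lambda(y)$ form a holomorphic line bundle. It projects isomorphically onto the deepest Hodge bundle of $\G_{n-\ell}$. The vector $s$ is primitive, so the polarization in (H1) gives
\begin{equation}\label{eq:pair}
Q\big(s,\overline{N_I^\ell s}\big)\neq0 .
\end{equation}

\begin{lemma}\label{lem:closure}
Let $S$, $I$ and $\ell$ be as above. Let $y$ be any point of $\bar S$, and let $s$ generate $F^n_y$. Then $s$ lies in $W^I_{n+\ell}$ but not in $W^I_{n+\ell-1}$. The vector $N_I^\ell s$ has non-zero image in $\Gr^{W^I}_{n-\ell}$.
\end{lemma}

\begin{proof}
By continuity, $N_I^{\ell+1}s=0$. The subbundles $\mathrm{Im}\,N_I^\ell$ and $F^{n-\ell}$ of $\bar\cW|_{\bar S}$ meet non-trivially at every point of $S$, hence also at $y$. For the bigrading at $y$, the operator $N_I$ has type $(-1,-1)$, so their intersection is $N_I^\ell F_y^n$. Therefore $N_I^\ell s\neq0$.

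Choose a Jordan basis for $N_I$ consisting of bihomogeneous vectors. It contains a multiple of $s$, because $\bigoplus_bH^{n,b}=\C s$. This vector is not in the image of $N_I$, so it starts a Jordan block. That block has size $\ell+1$, and both assertions follow.
\end{proof}

\begin{lemma}\label{lem:degree}
Let $Y\subset X$ be an irreducible closed subvariety of dimension $d\geq 1$ whose generic point lies in $S$. Let $Y^\circ$ be a smooth dense Zariski open subset of $Y\cap S$, and let $\theta$ be the Higgs field of $\G_{n-\ell}$. Then $(\bar L^d\cdot Y)>0$ if and only if the map $\xi\mapsto\theta(\xi)|_\lambda$ is injective on the tangent spaces of a non-empty Zariski open subset of $Y^\circ$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:closure}, $N_I^\ell$ identifies $\bar L|_{\bar S}$ with the canonical extension of the deepest Hodge bundle of $\G_{n-\ell}$. By Griffiths' curvature formula, the Chern form of its Hodge metric is a positive multiple of the semipositive form $\xi\mapsto|\theta(\xi)|_\lambda|^2$. Chern forms of Hodge bundles compute the Chern numbers of the canonical extensions \cite{CKS,Kol}. Applying this on a log resolution of $Y$, we see that $(\bar L^d\cdot Y)>0$ exactly when this form is definite somewhere.

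The Higgs field extends to the canonical extensions with logarithmic poles, so it is algebraic. The locus of injectivity is therefore Zariski open.
\end{proof}

\subsection{The limit line along a fibre}
Fix a fibre $\Phi=\phi^{-1}(x)$, with its reduced structure. It is connected, and a positive power of $\bar L$ is trivial on it.

\begin{lemma}\label{lem:const}
The lines $\lambda(y)$, $y\in\Phi$, form a locally constant subsheaf of $\cI_\C|_\Phi$. On the normalization of any irreducible curve in $\Phi$, its monodromy is unitary.
\end{lemma}

\begin{proof}
\emph{Inside a stratum.} Let $C\subset\Phi$ be an irreducible curve with generic point in $S$. Since $\bar L\cdot C=0$, Lemma \ref{lem:degree} and continuity show that $\theta|_\lambda$ vanishes along the smooth part of $C\cap S$. The image of $\lambda$ in $\G_{n-\ell}$ is therefore flat there. The flat Hermitian form defined by a polarization is definite on this image, so its monodromy is unitary.

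By transversality, the derivative along $C$ of a local section of $\lambda$ lies in $F^{n-\ell-1}\cap(\lambda+W^I_{n-\ell-1})$. By \eqref{eq:FW}, this space is $\lambda$. So $\lambda$ is flat in $\cI_\C$ along the smooth part of $C\cap S$. Every tangent vector to a smooth locally closed subvariety of $\Phi\cap S$ is tangent to a curve in that subvariety. Thus $\lambda$ is flat on all such subvarieties.

\emph{Specialization.} Let $\nu:\Delta\to\Phi$ be a non-constant holomorphic disc. Let $S$, with invariants $I$ and $\ell$, be the stratum containing the generic point of its Zariski closure. By the previous step, $\nu^*\lambda$ is flat outside a discrete set. We show that it is locally constant at a point of that set, say $\tau=0$.

Put $y=\nu(0)$, and let $J\supset I$ index the components of $D$ through $y$. Choose local equations $t_j$ for them, and put $z_j=\frac1{2\pi i}\log t_j$. Trivialize $\bar\cW$ near $y$ so that the multivalued flat sections are $\exp(-\sum_Jz_jN_j)v$, with $v\in\bar\cW_y$. For $j\in J\setminus I$ we have
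\[z_j\circ\nu=\frac{c_j}{2\pi i}\log\tau+a_j(\tau),\qquad c_j>0,\quad a_j\text{ holomorphic}.\]
Put $N'=\sum_{J\setminus I}c_jN_j$. For small $\tau\neq0$, flatness means that $\lambda(\nu(\tau))=\exp(-\sum_{J\setminus I}z_jN_j)\lambda_0$ for a fixed line $\lambda_0$. This expression is single-valued, so $N'\lambda_0=0$. Hence
\begin{equation}\label{eq:spec}
\lambda(\nu(\tau))=\exp\Big(-\sum_{J\setminus I}a_j(\tau)N_j\Big)\lambda_0 .
\end{equation}
Let $s$ generate $F^n_y$, and put $v=N_I^\ell s$. By Lemma \ref{lem:closure}, $v\neq0$, and $\C v$ is the limit of \eqref{eq:spec} as $\tau\to0$. In particular $N'v=0$.

The map $N_I^\ell$ is injective on $\Gr^{W^I}_{n+\ell}$, so $N'$ kills the class of $s$ in this graded piece. By (H3),
\[s\in W^J_{n+\ell}+W^I_{n+\ell-1}.\]
Both summands are bigraded subspaces at $y$, and $s$ spans one bigraded piece, say $H^{n,\ell'}$. By Lemma \ref{lem:closure}, $s\notin W^I_{n+\ell-1}$. So $s\in W^J_{n+\ell}$, which means that $\ell'\leq\ell$. On the other hand $0\neq v\in H^{n-\ell,\ell'-\ell}$, which gives $\ell'\geq\ell$.

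Therefore $\C v=H^{n-\ell,0}=\lambda(y)$. This line is killed by all the $N_j$ with $j\in J$. So \eqref{eq:spec} shows that $\lambda(\nu(\tau))=\lambda_0=\lambda(y)$ for small $\tau$, as required.

Any two points of a connected open subset of $\Phi$ are joined by a chain of holomorphic discs inside that subset. Hence $\lambda$ is locally constant on $\Phi$.
\end{proof}

\begin{proposition}\label{prop:invariant}
For every $y\in\Phi$, the line $\lambda(y)$ lies in the image of $H^0(\Phi,\cI_\C)\to\cI_{\C,y}$.
\end{proposition}

\begin{proof}
We must show that the rank one local system $\lambda$ on $\Phi$ is trivial. Let $\mu\subset\cI_\C|_\Phi$ be its complex conjugate. A local section $\gamma$ of $\cI_\C$ defines a holomorphic section $Q(\cdot,\gamma)$ of $\bar L^{-1}$. By \eqref{eq:pair}, this gives an isomorphism
\[\mu\otimes\cO_\Phi\simeq\bar L^{-1}|_\Phi .\]
So for some $a\geq1$, the bundle $\mu^{\otimes a}\otimes\cO_\Phi$ has a nowhere vanishing holomorphic section.

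On the normalization of any curve in $\Phi$, the local system $\mu$ is unitary by Lemma \ref{lem:const}. By the maximum principle, the section is flat on that curve. It is therefore flat on the smooth locus of $\Phi$, and by continuity on all of $\Phi$. Thus the monodromy of $\lambda$ takes values in the roots of unity.

Let $T_y\subset\cI_y$ be the smallest saturated sublattice whose complexification contains $\lambda(y)$. For $y'$ near $y$, the generization maps $\cI_y\to\cI_{y'}$ are injective with saturated image. By Lemma \ref{lem:const}, the $T_y$ therefore form a local system $T$ on $\Phi$. The sheaf $T/mT$ embeds in $\cI/m\cI$, hence in a constant sheaf, so $T$ has level $m$. The monodromy of $\lambda$ along a loop is an eigenvalue of that of $T$. By Lemma \ref{lem:Mink} it equals $1$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We need Deligne's semisimplicity theorem \cite[1.12--1.13]{Del87}. \emph{A polarizable complex variation on a smooth connected quasi-projective variety decomposes, as a variation, as $\bigoplus_b\bS_b\otimes M_b$. Here the $M_b$ are constant Hodge structures, and the $\bS_b$ are polarizable variations whose local systems are simple and pairwise non-isomorphic. The Hodge filtration of $\bS_b$ is determined by its local system up to a shift.} In particular, every direct summand of the underlying local system underlies a polarizable complex variation.

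\begin{proof}[Proof of Theorem \ref{thm:boundary}]
\emph{The local system.} Consider the constructible sheaf $\cE=\phi_*\cI$ on $P$. By proper base change, $\cE_x=H^0(\phi^{-1}(x),\cI)$.

For a section of $\cI$, the locus where its germ vanishes is open and closed. So is the locus where its germ is divisible by $m$. The fibres of $\phi$ are connected, so for $\phi(y)=x$ the maps
\[\cE_x\to\cI_y,\qquad\cE_x/m\cE_x\to\cI_y/m\cI_y\]
are injective. It follows that the stalks of $\cE$ have rank at most $2^{k^2}$, and that $\cE/m\cE$ is a subsheaf of a constant sheaf on $P$.

Choose a smooth dense Zariski open subset $Z^\circ\subset Z$ on which $\cE$ is locally constant. There it has level $m$. Let $\bS$ be the semisimplification of $\cE_\C|_{Z^\circ}$. It has trace level $m$.

\emph{The variation.} Choose an irreducible closed subvariety $Y\subset X$ mapping generically finitely onto $Z$. After shrinking $Z^\circ$, we may assume that $Y^\circ=Y\cap\phi^{-1}(Z^\circ)$ lies in one stratum $S$, with invariants $I$ and $\ell$, and that $\pi:Y^\circ\to Z^\circ$ is finite \'etale. We have $(\bar L^{\dim Y}\cdot Y)>0$. By Lemma \ref{lem:degree}, we may also assume that $\xi\mapsto\theta(\xi)|_\lambda$ is injective at every point of $Y^\circ$.

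The local system $\pi^{-1}\cE_\C$ embeds in $\cI_\C|_{Y^\circ}$. For the filtration induced by $W^I$, its graded pieces embed in those of the semisimple local system $\G=\bigoplus_a\G_{a,\C}|_{Y^\circ}$. The local system $\pi^{-1}\bS$ is semisimple, because $\pi$ is finite \'etale. It is thus isomorphic to a direct summand of $\G$. Then $\bS$ is a direct summand of $\pi_*\G$. By Deligne's theorem, $\bS$ underlies a polarized complex variation on $Z^\circ$.

\emph{The period map.} Decompose $\G_{n-\ell,\C}|_{Y^\circ}=\bigoplus_b\bS_b\otimes M_b$. The deepest Hodge bundle $\lambda$ has rank one, so it lies in a single summand $\bS_b\otimes M_b$. On that summand the Higgs field is $\theta_b\otimes1$, where $\theta_b$ is the Higgs field of $\bS_b$. Hence $\theta_b$ is injective on tangent vectors.

By Proposition \ref{prop:invariant}, the line $\lambda(y)$ lies in $\pi^{-1}\cE_\C\cap W^I_{n-\ell}$ for each $y\in Y^\circ$. The image of this local system in $\G_{n-\ell,\C}$ therefore has a non-zero component in $\bS_b\otimes M_b$. So the simple local system $\bS_b$ occurs in $\pi^{-1}\bS$.

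By the uniqueness in Deligne's theorem, a shift of the variation $\bS_b$ is a direct summand of the variation $\pi^{-1}\bS$. The Higgs field of $\bS$ is thus injective on the tangent spaces of $Z^\circ$. In other words, its period map is immersive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $m_0(k)=m_1(2^{k^2})$. By Brody's theorem for compact complex spaces \cite[Theorem 3.6.3]{Kob}, it suffices to show that every holomorphic map $f:\C\to P$ is constant.

Suppose that $f$ is not constant, and let $Z$ be the Zariski closure of its image. Take $Z^\circ$ and $\bS$ from Theorem \ref{thm:boundary}. The set $\Sigma=f^{-1}(Z\setminus Z^\circ)$ is closed and discrete. The variation $f^*\bS$ on $\C\setminus\Sigma$ has rank at most $2^{k^2}$ and trace level $m\geq m_0(k)$. By Theorem \ref{thm:Poinc}, its Higgs field vanishes. The period map of $\bS$ is immersive, so $f'=0$ on $\C\setminus\Sigma$. This is a contradiction.
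\end{proof}

Corollary \ref{cor:envelope} follows by applying the theorem to a smooth compactification, with simple normal crossing boundary, of a resolution of $Y(m)$.

\begin{remark}
The proof gives $\log m_1(k)=O(k^{9/2})$, and hence a very large value of $m_0(k)$. We have not tried to optimize it.
\end{remark}

\section{Proof of the applications}\label{sec:appl}

\begin{proof}[Proof of Theorem \ref{thm:emb}]
We may assume that $Y$ is irreducible. Take $m\geq m_0(k)$, where $k$ is the rank of the variation. By functoriality of the Baily--Borel compactification \cite{BFMT}, the cover $Y(m)\to Y$ extends to a morphism $Y(m)^\BB\to Y^\BB$.

The space $Y(m)^\BB$ is compact and hyperbolic, so the holomorphic maps from the unit disc $\Delta$ to it form a compact family. Every holomorphic map $\Delta\to Y$ lifts to $Y(m)$. Hence $\mathrm{Hol}(\Delta,Y)$ is relatively compact in $\mathrm{Hol}(\Delta,Y^\BB)$. By Kiernan's criterion \cite[\S5.1]{Kob}, this is equivalent to hyperbolic embedding.
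\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AN}]
In a local coordinate, $\omega$ is an absolute constant times $|\vartheta|^2dx\,dy$ \cite[Theorem 1.9]{BB}.

Suppose first that the universal cover of $B$ is $\C$. Then $\omega=0$ by Theorem \ref{thm:Poinc}. By the minimum principle, every component of $B(t)$ meets the compact set where $\log\sigma$ fails to be harmonic. So $\chi(B(t))$ is bounded above for large $t$, and the inequality holds.

Otherwise, let $p:\Delta\to B$ be the universal cover, and let $\omega_B$ be the hyperbolic area form on $B$. Apply \eqref{eq:Poinc} on $\Delta$ to a fixed radial cut-off function and to its images under $\mathrm{Aut}(\Delta)$. These all have the same Dirichlet integral. We find that $p^*\omega$ has mass at most $C_1k^9$ on each hyperbolic disc of radius $1$, where $C_1$ is absolute.

Put $G_r=\log^+\big(r/\max(1,\sigma)\big)$, so that $T_\omega(r)=\int_BG_r\,\omega$. For $x\in B$, let $MG_r(x)$ be the average of $G_r\circ p$ over the hyperbolic disc of radius $1$ centred at a lift of $x$. The function $G_r$ is subharmonic outside a compact set independent of $r$. So $G_r\leq MG_r$ outside a larger compact set, also independent of $r$. On that set $\omega$ has finite mass and $G_r\leq\log r$.

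By Fubini's theorem and the mass bound,
\[T_\omega(r)\leq\int_B(MG_r)\,\omega+O(\log r)\leq C_2k^9\int_BG_r\,\omega_B+O(\log r)=C_2k^9\,T_{\omega_B}(r)+O(\log r),\]
where $C_2$ is absolute. Finally, apply \cite[Corollary 6.1]{BB} with empty divisor. It bounds $T_{\omega_B}(r)$ by an absolute multiple of $-\mathfrak X_\sigma(r)$ plus $O(\log r)$, outside a set of finite measure. This proves the theorem.
\end{proof}

\end{document}
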